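\documentclass[a4paper,11pt]{article}
\usepackage[T1]{fontenc}
\usepackage{fullpage,amsmath,amssymb,amsthm,enumerate,hyperref}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{assumption}[theorem]{Assumption}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\R}{\mathbb{R}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cI}{\mathcal{I}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\Ran}{Ran}
\DeclareMathOperator{\osc}{osc}

\title{Partial $C^1$ regularity of viscosity solutions for degenerate
Isaacs equations in Hilbert spaces}
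\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove that Lipschitz viscosity solutions of degenerate parabolic Isaacs
equations, in $\R^n$ or in a Hilbert space, are continuously differentiable
along every direction in which all the controls diffuse. We assume no
convexity, and no ellipticity in the other directions. Along a direction of
uniform ellipticity the derivative has the dimension-free modulus of
continuity $(\log\log 1/r)^{-1/2}$. This modulus is optimal, already for an
equation with constant coefficients in $\R^6$. We give applications to
stochastic games with unbounded operators and to hedging.
\end{abstract}

\noindent\textbf{Keywords:} viscosity solution, Isaacs equation, Kolmogorov
equation, partial regularity, delay problem, hedging problem.

\medskip
\noindent\textbf{AMS 2020 subject classification:} 35B65, 35K65, 35R15,
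49L25, 49N70, 91G80.

\section{Introduction}

This paper is concerned with the differentiability of viscosity solutions of
\begin{equation}\label{eq:pde}
u_t+F(t,x,Du,D^2u)=0
\end{equation}
in a separable Hilbert space $H$, of finite or infinite dimension, where
\begin{equation}\label{eq:F}
F(t,x,p,X)=\inf_{\alpha}\sup_{\beta}\Big\{\tfrac12\Tr\big(\sigma_\theta
\sigma_\theta^*(t,x)X\big)+\langle b_\theta(t,x),p\rangle+f_\theta(t,x)\Big\},
\qquad \theta=(\alpha,\beta).
\end{equation}
Kolmogorov and Hamilton--Jacobi--Bellman (HJB) equations are special cases.
Lipschitz data give Lipschitz solutions, and for a degenerate equation one
cannot expect more in all directions. In hedging and in control, however, one
often needs only the derivatives along the noise. The question is whether
these derivatives always exist.

We show that they do. Suppose, to fix ideas, that $\theta$ ranges in a compact
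set and that the data are continuous, and Lipschitz in $x$. By
Theorem~\ref{th:main}, a viscosity solution which is locally Lipschitz in $x$
is differentiable at \emph{every} point $(t,x)$ along
\[
\cN(t,x)=\bigcap_\theta\overline{\Ran\sigma_\theta(t,x)},
\]
and the derivative is continuous. In particular, if the covariance operators
are injective, the solution is G\^ateaux differentiable everywhere. If
$\sigma_\theta\sigma_\theta^*\ge\lambda\, e\otimes e$ for all $\theta$, then
$\partial_eu$ has locally the modulus of continuity
\begin{equation}\label{eq:modulus}
\frac{C}{\sqrt{\lambda\log\log(1/r)}},
\end{equation}
with $C$ independent of the dimension. In $\R^n$ the same holds for every
Lipschitz degenerate elliptic operator $F(D^2u)$ which is uniformly elliptic
in the single direction $e$ (Theorem~\ref{th:general}). Neither the space
$\cN$ nor the modulus \eqref{eq:modulus} can be improved
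(Remark~\ref{rem:N} and Theorem~\ref{th:sharp}). Thus partial $C^1$
regularity holds throughout this class, while partial $C^{1,\alpha}$
regularity fails.

Our starting point is the paper of Rosestolato and \'Swi\k{e}ch \cite{RS}.
They obtained $C^{1+\alpha}$ regularity of finite dimensional sections for
Kolmogorov equations with an unbounded operator $A$. There the second order
term involves only finitely many variables and is nondegenerate in them, and
the data are Lipschitz in a weak norm $|\cdot|_B$ associated with $A$. De Feo,
Federico and \'Swi\k{e}ch \cite{DFS} extended the result to HJB equations with
the same structure, using a reduction which goes back to Lions
\cite{Lions88}. These proofs freeze the remaining variables and regard the
terms containing them as a bounded source. This is no longer possible for a
Lipschitz solution when those variables diffuse too.

A second group of results relies on a one-sided bound for second derivatives.
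See Krylov \cite[Ch.~4]{Krylov} in $\R^n$, and \cite{Lions88,DSW} in Hilbert
spaces. The closest statement to ours is due to Federico, Ferrari and
Rosestolato \cite{FFR}: semiconvex supersolutions of HJB equations in $\R^n$
are differentiable along the ranges of the diffusion matrices. Semiconvexity
is not available for Lipschitz data, nor for games. For semilinear equations
there are approaches through backward equations and partial smoothing, see
\cite{FT,GM,FGS}. For nonconvex operators, the $C^{1,\alpha}$ estimates of
\cite{Tru,Caf,Wang} require uniform ellipticity and finite dimension, since
they rest on the Krylov--Safonov theory. To our knowledge,
Theorems~\ref{th:main}, \ref{th:general} and \ref{th:sharp} are new also in
finite dimensions.

The proof uses only the comparison principle. We adjoin a real variable $s$,
which represents the Brownian motion moving the state along $e$. We then weight
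the solution by a caloric function of $(t,s)$ that favours very fast
excursions of $s$. During such an excursion the other components of the state
move comparatively little, so the increment of $u$ is determined by its slope
along one long segment. If this slope is below $\sup\partial_eu$, maximizing
in $s$ produces a subsolution which lowers $\sup\partial_eu$ in a smaller
cylinder. An excursion of length $R$ in unit time gives precision $1/R$, at
the cost of a factor $\exp(-CR^2)$. This explains the iterated logarithm.
Weighting a solution by a martingale in order to reach its derivative is the
idea of the Bismut--Elworthy--Li formula \cite{EL}, and
Section~\ref{sec:general} uses a partial version of the reflection behind the
Ishii--Lions method \cite{IL}. A different multi-point maximum principle, for
Hessian equations, appears in \cite{HLT}.

After the financial motivation, Section~\ref{sec:prelim} collects the
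assumptions and the tools from the theory of viscosity solutions.
Section~\ref{sec:reg} contains the regularity theorems and
Section~\ref{sec:sharp} their optimality. Unbounded operators and hedging are
treated in Section~\ref{sec:unb}.

\subsection{Motivation from finance}\label{sec:finance}

Consider a market with zero interest rate and a stock whose volatility depends
on its history and on an unknown scenario $\theta_t$:
\[
dR_t=\nu_{\theta_t}\big(t,R_t,\{R_{t+s}\}_{s<0}\big)\,dW_t.
\]
As recalled in \cite[Section~1.1]{RS}, the pair
$X_t=(R_t,R_{t+\cdot})$ solves an evolution equation in
$H=\R\times L^2(\R^-)$, whose linear part can be taken to generate a
contraction semigroup. The worst case price of a claim $h(X_T)$ is
$u(t,x)=\sup_{\theta(\cdot)}\E\,h(X^{t,x}_T)$. The natural hedge holds
$D_{x_0}u(t,X_t)$ shares, where $x_0$ is the present price.

Suppose that the scenarios range in a compact set, that $\nu$ is continuous and
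does not vanish, and that $\nu$ and $h$ are Lipschitz in the norm of $H$. We
prove in Section~\ref{sec:unb} that $D_{x_0}u$ exists, that it is continuous on
$(0,T)\times H$, and that
\[
u(0,x)+\int_0^TD_{x_0}u(t,X_t)\,dR_t\ \ge\ h(X_T)
\]
in every scenario. With a single scenario there is equality, which is the
replication formula that motivated \cite{RS}. The norm $|\cdot|_B$ plays no
role. Hedging formulas for path-dependent prices with one continuous vertical
derivative were obtained by other means in \cite{BLT}.

\section{Preliminaries}\label{sec:prelim}

\subsection{Notation and assumptions}

Let $H$ and $\Xi$ be real separable Hilbert spaces. We write $L_2(\Xi,H)$ for
the Hilbert--Schmidt operators, $\|\cdot\|_2$ for their norm, and $\|\cdot\|$
for the operator norm. We fix finite rank orthogonal projections $\Pi_n$
increasing to the identity of $H$, and set $\Pi_n^\perp=I-\Pi_n$. Open balls
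are denoted by $B_r(x)$, and
\[
Q_r(t,x)=[t,t+r^2]\times\overline B_r(x),\qquad B_r=B_r(0),\qquad Q_r=Q_r(0,0).
\]
Let $\Theta=\cA\times\cB$ be a product of nonempty sets. To make the class of
equations stable under $u\mapsto-u$, we allow in \eqref{eq:F} both
$\inf_\alpha\sup_\beta$ and $\sup_\alpha\inf_\beta$, and denote either
operation by $\cI$. It is monotone and positively homogeneous, and it commutes
with the addition of constants. Let $\cO\subset\R\times H$ be open.

\begin{assumption}\label{ass}
The functions $\sigma_\theta\colon\cO\to L_2(\Xi,H)$,
$b_\theta\colon\cO\to H$ and $f_\theta\colon\cO\to\R$ satisfy the following,
uniformly in $\theta$.
\begin{enumerate}[(i)]
\item Near each point of $\cO$ they are bounded, and Lipschitz in $x$
uniformly in $t$.
\item For each $x$ they are continuous in $t$.
\item For each $(t,x)$, $\|\Pi_n^\perp\sigma_\theta(t,x)\|_2\to0$ as
$n\to\infty$.
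\end{enumerate}
\end{assumption}

Condition (iii) is the usual one for comparison in Hilbert spaces
\cite{Lions89,FGS}, and it is void in $\R^n$. Conditions (ii) and (iii) hold if
$\Theta$ is a compact metric space and the data are jointly continuous in
$(\theta,t,x)$. We call this the \emph{compact case}.

\begin{definition}
A continuous function $u$ is a viscosity subsolution of \eqref{eq:pde} if
$\varphi_t+F(t,x,D\varphi,D^2\varphi)\ge0$ at every local maximum point of
$u-\varphi$, for every $\varphi\in C^2$. It is a supersolution if the opposite
inequality holds at local minimum points, and a solution if it is both.
\end{definition}

For $Q\subset\cO$, $\delta>0$ and $e\in H$ we set
\[
\cK_Q(\delta,e)=\sup_{(t,x)\in Q,\ \theta\in\Theta}\ \inf_{k\in\Xi}
\big\{|e-\sigma_\theta(t,x)k|+\delta|k|\big\}.
\]
This is a seminorm in $e$, bounded by $|e|$ and nondecreasing in $\delta$.
Hence the set of \emph{noise directions}
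\[
\cN(t,x)=\big\{e\in H:\ \lim_{\delta\to0}\cK_{\{(t,x)\}}(\delta,e)=0\big\}
\]
is a closed subspace. The infimum over $k$ decreases to the distance from $e$
to $\Ran\sigma_\theta(t,x)$ as $\delta\downarrow0$. In the compact case it is
upper semicontinuous in $\theta$, so Dini's theorem gives
\begin{equation}\label{eq:N}
\cN(t,x)=\bigcap_\theta\overline{\Ran\sigma_\theta(t,x)}.
\end{equation}
If $\sigma_\theta\sigma_\theta^*\ge\lambda\,e\otimes e$ on $Q$ for all
$\theta$, then $e=\sigma_\theta k$ with $|k|\le\lambda^{-1/2}$. In that case
$\cK_Q(\delta,e)\le\delta/\sqrt\lambda$.

We denote by $P_e^+(u;Q)$ and $P_e^-(u;Q)$ the supremum and the infimum of
\begin{equation}\label{eq:quot}
\frac{u(t,x+se)-u(t,x)}{s}
\end{equation}
over $s\ne0$ and $(t,x),(t,x+se)\in Q$, and we put
$\osc_e(u;Q)=P_e^+(u;Q)-P^-_e(u;Q)$. For a smooth function on a cylinder this
is the oscillation of $\partial_eu$. We say that $u$ is \emph{strictly
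differentiable} at $(t_0,x_0)$ along $e$ if \eqref{eq:quot} has a limit
$\partial_eu(t_0,x_0)$ as $(t,x,s)\to(t_0,x_0,0)$. Equivalently, $\osc_e$ is
arbitrarily small on suitable neighbourhoods of the point.

\begin{definition}
Let $0<\eta\le1/4$ and $Q_\rho\subset\cO$. A solution $u$ is
$\eta$-normalized in $Q_\rho$ if the following hold there, for all $\theta$:
$u$ is $1$-Lipschitz in $x$; $\|\sigma_\theta\|_2\le1$;
$|b_\theta|,|f_\theta|\le\eta$; and $\sigma_\theta,b_\theta,f_\theta$ are
$\eta$-Lipschitz in $x$.
\end{definition}

In this case, for $0<r\le1$, the function $u(r^2t,rx)/r$ is
$r\eta$-normalized in $Q_{\rho/r}$. Its equation has diffusion coefficients
$\sigma_\theta(r^2t,rx)$.

\subsection{Auxiliary results on viscosity solutions}

We use two known facts. The first is the perturbed optimization theorem of
Ekeland--Lebourg and Stegall \cite{EkL,Stegall}. Consider an upper
semicontinuous function, bounded above and not identically $-\infty$, on a
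closed bounded convex subset of a Hilbert space. After the addition of a
suitable linear functional of arbitrarily small norm it has a \emph{strong}
maximum, that is, a maximum point to which all maximizing sequences converge.

The second is Lions' form of the theorem of sums, see \cite{Lions89},
\cite{CKS} and \cite[Section~3.2]{FGS}. Let $w,v$ be continuous, and let
$w(t,x)-v(t',y)-\frac{1}{2\nu}|x-y|^2-\frac j2(t-t')^2$ have a local maximum at
$(t,x,t',y)$. Put $a=j(t-t')$ and $p=(x-y)/\nu$. Then for every $n$ there are
bounded self-adjoint operators $X,Y$ such that
\begin{equation}\label{eq:sums}
\begin{gathered}
\big(a,p,X+\tfrac2\nu\Pi_n^\perp\big)\in\overline{\mathcal P}^{2,+}w(t,x),
\qquad
\big(a,p,Y-\tfrac2\nu\Pi_n^\perp\big)\in\overline{\mathcal P}^{2,-}v(t',y),\\
\langle X\xi,\xi\rangle-\langle Y\xi',\xi'\rangle\le\tfrac3\nu|\xi-\xi'|^2
\qquad\forall\,\xi,\xi'\in H.
\end{gathered}
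\end{equation}
Here $\overline{\mathcal P}^{2,\pm}$ are the closed parabolic semijets. The
viscosity inequalities extend to them because $F$ is continuous.

The next two lemmas are quantitative versions of standard arguments. The first
argument is Kruzhkov's, see \cite{Gilding}.

\begin{lemma}\label{lem:time}
If $u$ is $\eta$-normalized in $Q_{\rho+2}$, then
$|u(t,x)-u(t',x)|\le5|t-t'|^{1/2}$ for $t,t'\in[0,1]$ and $|x|\le\rho$.
\end{lemma}

\begin{proof}
Let $t<t'$, $\delta=2\sqrt{t'-t}$ and
$N=\max_{s\in[t,t']}(u(s,x)-u(t',x))\ge0$. Since $2\eta\delta\le1$,
\[
\psi(s,y)=u(t',x)+\delta+\frac{N}{\delta^2}|y-x|^2
+\Big(\frac{2N}{\delta^2}+\eta\Big)(t'-s)
\]
is a classical supersolution in $[t,t']\times\overline B_\delta(x)$. It
dominates $u$ where $s=t'$ or $|y-x|=\delta$. Therefore $u\le\psi$. Indeed,
otherwise, for small $\eps>0$, a small linear perturbation of
$u-\psi-\eps/(s-t)$ would have an interior maximum, contradicting the
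subsolution property. Taking $y=x$ we get $N\le\delta+N/2+\eta(t'-t)$, so
$N\le5\sqrt{t'-t}$. The same argument applies to $-u$.
\end{proof}

\begin{lemma}\label{lem:comp}
Let $u$ be $\eta$-normalized in $Q_{\rho+4}$. Let $c\ge0$, $0<\tau\le1$, and
let $\xi\colon[0,1]\to\overline B_\tau$ be continuous. Suppose that $w$ is
bounded and continuous on $[0,1]\times\overline B_\rho$ and is a viscosity
subsolution of
\[
w_t+F(t,x+\xi(t),Dw,D^2w)+c=0\qquad\text{in }(0,1)\times B_\rho.
\]
If $w\le u$ where $t=1$ or $|x|=\rho$, then $w\le u+c+15\eta\tau$ on
$[0,1]\times\overline B_\rho$.
\end{lemma}

\begin{proof}
Let $\nu=\eta\tau$, $E>c+14\eta\tau$ and $\delta>0$. It is enough to show that
\[
\Psi(t,x,y)=w(t,x)-u(t,y)-\frac{|x-y|^2}{2\nu}-E(1-t)-\frac\delta t\le\frac\nu2
\]
on $(0,1]\times\overline B_\rho\times\overline B_{\rho+2}$. This holds if $t=1$
or $|x|=\rho$, because $u$ is $1$-Lipschitz. Suppose that it fails somewhere.
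After a linear perturbation of norm at most $\eps$, with $\eps$ small, $\Psi$
has a strong maximum at a point $(\bar t,\bar x,\bar y)$ with $0<\bar t<1$ and
$|\bar x|<\rho$. Comparing with $(\bar t,\bar x,\bar x)$ gives
$|\bar x-\bar y|\le3\nu$, so the point is interior.

Now replace $u(t,y)$ by $u(t',y)$, subtract $\frac j2(t-t')^2$, and add a
further linear perturbation of norm at most $1/j$ so that a maximum is
attained. By Lemma~\ref{lem:time}, $u$ is uniformly continuous. Hence the
maximum points give a maximizing sequence for the previous problem, and they
converge to $(\bar t,\bar x,\bar t,\bar y)$. We apply \eqref{eq:sums}, with the
smooth terms in one group of variables absorbed into $w$ and $u$, and subtract
the two viscosity inequalities. Letting $n\to\infty$ and then $j\to\infty$, and
using Assumption~\ref{ass}(iii) and (ii), we obtain
\[
E\le c+\frac{3}{2\nu}\eta^2d^2+3\eta d+\eta d+O(\eps),\qquad
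d=|\bar x+\xi(\bar t)-\bar y|\le\tau+3\nu\le2\tau .
\]
Thus $E\le c+14\eta\tau+O(\eps)$, which is false for small $\eps$.
\end{proof}

The last lemma allows test functions to depend on an additional real variable
$s$. Given $k_\theta\in\Xi$ with $|k_\theta|\le1$, define
\[
\cL_\theta\varphi=\varphi_t+\tfrac12\Tr(\sigma_\theta\sigma_\theta^*D^2\varphi)
+\langle\sigma_\theta k_\theta,D\varphi_s\rangle+\tfrac12\varphi_{ss}
+\langle b_\theta,D\varphi\rangle ,
\]
where $D$ acts on the variable $x\in H$ only.

\begin{lemma}\label{lem:extra}
Let $u$ be a subsolution of \eqref{eq:pde} and let $\varphi\in C^2$. If
$u(t,x)-\varphi(t,x,s)$ has a local maximum at $(\bar t,\bar x,\bar s)$, then at
that point $\varphi_s=0$ and $\cI\{\cL_\theta\varphi+f_\theta\}\ge0$, for every
choice of the vectors $k_\theta$.
\end{lemma}

\begin{proof}
Clearly $\varphi_s=0$ and $\varphi_{ss}\ge0$. Let $q=D\varphi_s$ and
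$c>\varphi_{ss}$. We test $u$ with
$\varphi(t,x,\bar s-\langle q,x-\bar x\rangle/c)$. At $(\bar t,\bar x)$ this
function has first derivatives $\varphi_t$, $D\varphi$, and Hessian
\[
D^2\varphi-\frac2c\,q\otimes q+\frac{\varphi_{ss}}{c^2}\,q\otimes q
\le D^2\varphi-\frac1c\,q\otimes q.
\]
Since $-\frac1{2c}|\sigma_\theta^*q|^2\le
\langle\sigma_\theta k_\theta,q\rangle+\frac c2$, the claim follows as
$c\downarrow\varphi_{ss}$.
\end{proof}

\begin{remark}\label{rem:f}
In these three lemmas the bound on $f_\theta$ was used only through
$|F(t,x,0,0)|\le\eta$.
\end{remark}

\section{Regularity along the noise directions}\label{sec:reg}

Assumption~\ref{ass} is in force in Sections~\ref{sec:decay} and
\ref{sec:diff}.

\subsection{Decay of the oscillation}\label{sec:decay}

Fix $R\ge30$. Set $\mu=25R$, $\kappa=\exp(-40R^2)$,
$\overline m=\mu\cosh(\mu R)$, and
\[
m(t,s)=\exp(-\mu^2t/2)\sinh(\mu s),\qquad
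\zeta(t,y,s)=10-20t+\frac{4s}{R}-2\sqrt{1+|y|^2}.
\]
For $t\in[0,1]$, $s\in[0,R]$ and $y\in H$ we have
\begin{equation}\label{eq:m}
m_t+\tfrac12m_{ss}=0,\qquad 0\le25R\,m\le m_s\le\overline m,\qquad
|D\zeta|\le2,\qquad\|D^2\zeta\|\le2 .
\end{equation}
The first identity gives the product rule
\begin{equation}\label{eq:product}
\cL_\theta(mg)=m\,\cL_\theta g
+m_s\big(\langle\sigma_\theta k_\theta,Dg\rangle+g_s\big).
\end{equation}

\begin{lemma}\label{lem:decay}
Let $u$ be $\eta$-normalized in $Q_{2R}$ with $\eta\le\kappa/32$, and let
$|e|\le1$. Suppose that for all $(t,x)\in Q_{2R}$ and all $\theta$ there is
$k\in\Xi$ such that
\begin{equation}\label{eq:approx}
|k|\le1,\qquad|e-\sigma_\theta(t,x)k|\le1/R .
\end{equation}
If $\osc_e(u;Q_{2R})\ge50/R$, then
$\osc_e(u;Q_{1/5})\le\osc_e(u;Q_{2R})-\kappa/2$.
\end{lemma}

\begin{proof}
The number $(u(0,Re)-u(0,0))/R$ lies between $P^-_e(u;Q_{2R})$ and
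$P^+_e(u;Q_{2R})$, at distance at least $25/R$ from one of them. Replacing $u$
by $-u$ if necessary, and adding a constant, we may assume that
\[
u(0,0)=0,\qquad u(0,Re)\le PR-25,\qquad\text{where } P=P_e^+(u;Q_{2R})\in[-1,1].
\]
It suffices to prove that $P_e^+(u;Q_{1/5})\le P-\kappa/2$.

\emph{Step 1: the perturbation.} On $[0,1]\times\overline B_{2R}$ define
\[
g(t,x,s)=\zeta(t,x-se,s)-Ps,\qquad
G(t,x)=\max_{0\le s\le R}m(t,s)\big(u(t,x)+g(t,x,s)\big).
\]
The function $G$ is bounded and continuous, and $G\ge0$ because $m(t,0)=0$. By
Lemma~\ref{lem:time}, $u(t,x)\le u(0,se)+5+|x-se|$. Hence
\[
u+g\le[u(0,se)-Ps]+19-20t-|x-se| .
\]
The bracket is nonpositive, and it is at most $-25$ when $s=R$. It follows that
\begin{equation}\label{eq:bdry}
G(t,x)=0\qquad\text{if }t=1\text{ or }|x|\ge R+20,
\end{equation}
and that every maximizer $s$ belongs to $(0,R)$ when $G>0$. If $t\le1/25$ and
$|x|\le1$, then $u(t,x)\ge-2$ and
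$g(t,x,1)\ge10-\frac45-2\sqrt5-1>3$. Therefore
\begin{equation}\label{eq:gain}
G(t,x)\ge m(t,1)\ge\exp(-\mu^2/50-\mu R)\,\overline m\ge\kappa\,\overline m
\qquad\text{if }t\le\tfrac1{25},\ |x|\le1 .
\end{equation}

\emph{Step 2: a subsolution.} Let $0<\tau\le1/2$ and
$\lambda=\tau/\overline m$. We claim that $v=u+\lambda G$ is a viscosity
subsolution of
\begin{equation}\label{eq:v}
v_t+F(t,x,Dv,D^2v)+\tau\big(P-\langle e,Dv\rangle\big)+3\tau^2=0
\qquad\text{in }(0,1)\times B_{2R}.
\end{equation}
Observe first that the gradient $p$ of a test function touching $u$ from above
satisfies
\begin{equation}\label{eq:p}
|p|\le1,\qquad\langle e,p\rangle\le P .
\end{equation}
Let $\psi$ touch $v$ from above at $(\bar t,\bar x)$. If $G(\bar t,\bar x)=0$,
then $\psi$ also touches $u$ from above, and the required inequality follows
from \eqref{eq:pde} and \eqref{eq:p}.

Otherwise let $\bar s\in(0,R)$ be a maximizer, and define $\varphi(t,x,s)$ by
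\begin{equation}\label{eq:phi}
\psi=\varphi+\lambda m(\varphi+g).
\end{equation}
Near $(\bar t,\bar x,\bar s)$ we have $u+\lambda m(u+g)\le v\le\psi$, with
equality at that point. Thus $u\le\varphi$ there, again with equality at the
point. From now on everything is evaluated at $(\bar t,\bar x,\bar s)$. Choose
$k_\theta$ as in \eqref{eq:approx}. By Lemma~\ref{lem:extra}, $\varphi_s=0$ and
$\cI\{\cL_\theta\varphi+f_\theta\}\ge0$. By \eqref{eq:phi} and
\eqref{eq:product},
\[
\cL_\theta\psi+f_\theta=(1+\lambda m)(\cL_\theta\varphi+f_\theta)
+\lambda m(\cL_\theta g-f_\theta)
+\lambda m_s\big(\langle\sigma_\theta k_\theta,D\varphi+Dg\rangle+g_s\big).
\]
The three second order terms of $\cL_\theta g$ are at least $-1$, $-2$ and
$-1$. Hence $\cL_\theta g-f_\theta\ge-20-4-3\eta\ge-25$. Since
$|D\varphi+D\zeta|\le3$, we also have
\[
\langle\sigma_\theta k_\theta,D\varphi+Dg\rangle+g_s
=\langle e,D\varphi\rangle-P+\frac4R
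+\langle\sigma_\theta k_\theta-e,D\varphi+D\zeta\rangle
\ge\langle e,D\varphi\rangle-P+\frac1R .
\]
We now use $m_s/R\ge25m$, $\lambda m_s\le\tau$ and
$\langle e,D\varphi\rangle\le P$, and get
\[
\cL_\theta\psi+f_\theta\ge(1+\lambda m)(\cL_\theta\varphi+f_\theta)
+\tau\big(\langle e,D\varphi\rangle-P\big).
\]
As $\psi$ does not depend on $s$, applying $\cI$ yields
$\psi_t+F(\bar t,\bar x,D\psi,D^2\psi)\ge\tau(\langle e,D\varphi\rangle-P)$.
Finally $|D\psi-D\varphi|\le3\lambda m\le3\tau$ by \eqref{eq:phi}. This proves
the claim.

\emph{Step 3: comparison.} The additional drift in \eqref{eq:v} is removed by a
translation. The function
\[
w(t,x)=v\big(t,x+\tau(1-t)e\big)-\tau(1-t)P
\]
is a subsolution of the equation in Lemma~\ref{lem:comp}, with
$\xi(t)=\tau(1-t)e$, $c=3\tau^2$ and $\rho=R+21$. By \eqref{eq:bdry} and the
definition of $P$, we have $w\le u$ where $t=1$ or $|x|=\rho$. Therefore
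$w\le u+3\tau^2+15\eta\tau$. For $(t,x)\in Q_{1/5}$ this and \eqref{eq:gain}
give
\[
u\big(t,x+\tau(1-t)e\big)-u(t,x)\le\tau(1-t)P-\tau\kappa+3\tau^2+15\eta\tau .
\]
Divide by $\tau(1-t)$ and let $\tau\to0$. The upper right Dini derivative of
$u$ along $e$ is then at most $P-\kappa+16\eta\le P-\kappa/2$ at every point of
$Q_{1/5}$. Since $u$ is Lipschitz in $x$, the same bound holds for
$P_e^+(u;Q_{1/5})$.
\end{proof}

\subsection{Differentiability of solutions}\label{sec:diff}

\begin{theorem}\label{th:main}
Let Assumption~\ref{ass} hold. Let $u$ be a viscosity solution of
\eqref{eq:pde} in $\cO$ which, near each point, is Lipschitz in $x$ uniformly
in $t$.
\begin{enumerate}[(i)]
\item Let $Q=Q_{r_0}(t_0,x_0)\subset\cO$ with $r_0\le1$. Let $M\ge1$ bound, on
$Q$, the norms of $\sigma_\theta,b_\theta,f_\theta$ and the Lipschitz constants
in $x$ of $\sigma_\theta,b_\theta,f_\theta,u$. Then, for all $e\in H$ and
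$0<r\le r_0/(64M)$,
\[
\osc_e\big(u;Q_r(t_0,x_0)\big)\le420M^2\,
\cK_Q\Big(\Big(\log\log\frac{r_0}{4Mr}\Big)^{-1/2},\,e\Big).
\]
\item At every $(t,x)\in\cO$, $u$ is strictly differentiable along every
$e\in\cN(t,x)$. There is a unique vector $D_\cN u(t,x)\in\cN(t,x)$ such that
$\partial_eu(t,x)=\langle D_\cN u(t,x),e\rangle$ for all these $e$.
\item The function $(t,x,e)\mapsto\partial_eu(t,x)$ is continuous on
$\{(t,x,e):e\in\cN(t,x)\}$.
\end{enumerate}
\end{theorem}

\begin{proof}
(i) Suppose first that $u$ is $\frac14$-normalized in $Q_1$, that $|e|\le1$, and
that \eqref{eq:approx} can be satisfied throughout $Q_1$ for some $R\ge30$. Let
$\rho_j=\kappa(10R)^{-j}$. After rescaling by the factor $\rho_j/(2R)$,
Lemma~\ref{lem:decay} shows that
\[
\osc_e(u;Q_{\rho_j})\ge50/R\quad\Longrightarrow\quad
\osc_e(u;Q_{\rho_{j+1}})\le\osc_e(u;Q_{\rho_j})-\kappa/2 .
\]
These oscillations are nonincreasing in $j$ and lie in $[0,2]$. They are
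therefore below $50/R$ for $j=\lceil4/\kappa\rceil$. For this $j$ we have
$\log(1/\rho_j)\le\exp(49R^2)$. Hence
\begin{equation}\label{eq:iter}
\osc_e(u;Q_\rho)\le50/R\qquad\text{if }\log\log(1/\rho)\ge49R^2 .
\end{equation}

Keep $u$ normalized, and let $e$ be arbitrary. Let $\rho\le1/16$,
$\delta=(\log\log1/\rho)^{-1/2}\le1$, $R=1/(7\delta)$, and
$N>\cK_{Q_1}(\delta,e)$. Put $e'=\delta e/N$. For each $(t,x)\in Q_1$ and each
$\theta$ there is $k$ with
\[
|e'-\sigma_\theta(t,x)k|+\delta|k|<\delta .
\]
It follows that $|e'|\le1$ and that $e'$ satisfies \eqref{eq:approx}. If
$R\ge30$, then \eqref{eq:iter} gives $\osc_{e'}(u;Q_\rho)\le350\delta$. If
$R<30$, then $\osc_{e'}(u;Q_\rho)\le2\le420\delta$. In both cases
$\osc_e(u;Q_\rho)\le420N$.

In general, let $\lambda=r_0/(4M)$. The function
$u(t_0+\lambda^2t,x_0+M\lambda x)/(M^2\lambda)$ is $\frac14$-normalized in
$Q_1$, with coefficients $\sigma_\theta/M$, $\lambda b_\theta/M$ and
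$\lambda f_\theta/M^2$. The previous estimate, for the direction $e/M$ and
$\rho=r/\lambda$, gives (i).

(ii) Let $e\in\cN(t_0,x_0)$ and $\eps>0$. Let $M$ be a constant as in (i) for a
fixed neighbourhood of the point. Choose $\delta>0$ with
$\cK_{\{(t_0,x_0)\}}(\delta,e)<\eps$. The corresponding vectors $k$ have norm at
most $\eps/\delta$, and the $\sigma_\theta$ are equicontinuous at $(t_0,x_0)$.
Hence $\cK_V(\delta,e)\le2\eps$ for a smaller neighbourhood $V$. Fix $r_0\le1$
such that $Q_{r_0}(t,x_0)\subset V$ for $t_0-r_0^2\le t\le t_0$. For small $r$,
part (i) gives
\[
\osc_e\big(u;Q_r(t_0-r^2/2,x_0)\big)\le840M^2\eps ,
\]
and this cylinder is a neighbourhood of $(t_0,x_0)$. So $u$ is strictly
differentiable along $e$. It follows directly from the definition that strict
derivatives are linear in the direction. Since $|\partial_eu|\le M|e|$, the
vector $D_\cN u$ exists.

(iii) Let $e\in\cN(t,x)$, and let $V$ be a small open neighbourhood of $(t,x)$.
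If $(t',x')\in V$ and $e'\in\cN(t',x')$, then
$|\partial_{e'}u(t',x')-\partial_eu(t,x)|\le\osc_e(u;V)+M|e-e'|$. We conclude by
(ii).
\end{proof}

Combining the theorem with \eqref{eq:N} we obtain full differentiability for
nondegenerate noise.

\begin{corollary}
In the compact case, suppose that all the operators
$\sigma_\theta\sigma_\theta^*(t,x)$ are injective. Then every solution as in
Theorem~\ref{th:main} is G\^ateaux differentiable in $x$ at every point, and
$Du$ is continuous from $\cO$ to $H$ with its weak topology.
\end{corollary}

\begin{remark}
Theorem~\ref{th:main} covers terms $f_\theta(t,x,u)$ which are also Lipschitz in
$u$, since the solution can be inserted in them. It covers stationary
equations as well, by regarding their solutions as functions of $(t,x)$.
\end{remark}

\subsection{General operators depending on the Hessian}\label{sec:general}

In Lemma~\ref{lem:decay} we multiplied the solution by a weight, and this
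required $f_\theta$ to be bounded. An arbitrary elliptic operator $F(D^2u)$
need not have a representation \eqref{eq:F} with bounded $f_\theta$. For such
operators we translate the solution instead. Let $H=\R^n$ and assume that
\begin{equation}\label{eq:ell}
F(0)=0,\qquad\tfrac12\langle Ye,e\rangle\le F(X+Y)-F(X)\le\tfrac12\|Y\|
\quad\text{for all symmetric $X$ and $Y\ge0$}.
\end{equation}
Every Lipschitz operator with $F(X+Y)-F(X)\ge\lambda\langle Ye,e\rangle$ for
$Y\ge0$ and some $\lambda>0$ is reduced to this case by rescaling $t$ and $e$
and adding a multiple of $t$ to the solution.

\begin{theorem}\label{th:general}
Let \eqref{eq:ell} hold. Let $u$ be a viscosity solution of $u_t+F(D^2u)=0$
near $Q_1$, $L$-Lipschitz in $x$. Then $\partial_eu$ exists and is continuous
in the interior of $Q_1$, and
\[
\osc_e(u;Q_r)\le420L\,(\log\log1/r)^{-1/2}\qquad\text{for }0<r\le1/16 .
\]
\end{theorem}

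\begin{proof}
We may take $L=1$. Note that $|e|\le1$. The operator $F$ is Lipschitz, and
$2DF$ belongs almost everywhere to $\cB=\{a:a\ge e\otimes e,\ \Tr a\le1\}$.
Hence
\[
F(X)=\inf_Y\sup_{a\in\cB}\big\{\tfrac12\Tr(a(X-Y))+F(Y)\big\}.
\]
This is \eqref{eq:F} with $\sigma_\theta=a^{1/2}$, $b_\theta=0$ and constant
$f_\theta$. By Remark~\ref{rem:f}, Lemmas~\ref{lem:time}--\ref{lem:extra}
apply. We can choose $|k_\theta|\le1/2$ with $\sigma_\theta k_\theta=e/2$.
Condition \eqref{eq:ell} is preserved by $u\mapsto-u$ and by parabolic
rescaling. It is therefore enough to prove the conclusion of
Lemma~\ref{lem:decay} for a $1$-Lipschitz solution in $Q_{2R}$, and then to
iterate as in Theorem~\ref{th:main}.

Let $P=P_e^+(u;Q_{2R})$. As before, we may assume that
$u(0,Re/2)-u(0,-Re/2)\le PR-25$. Put $\lambda=1/(14\sinh\mu R)$ and
$\rho=R/2+7$. On $[0,1]\times\overline B_\rho$ define
\[
w(t,x)=\max_{0\le s\le R}\big\{u(t,x+se)-Ps
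+\lambda\,m(t,s)\,\zeta(t,x+se/2,s)\big\}\ \ge\ u(t,x).
\]
The expression in braces can exceed $u(t,x)$ only if $s>0$ and $\zeta>0$. The
latter forces $t<1$ and $|x+se/2|<7$. So $w=u$ where $t=1$ or $|x|=\rho$. If
$s=R$ and $|x+Re/2|<7$, then by Lemma~\ref{lem:time} the expression is at most
$u(t,x)-25+2(7+5)+1=u(t,x)$. Thus maximizers belong to $(0,R)$ wherever $w>u$.

We check that $w$ is a subsolution. Let $\psi$ touch $w$ from above at
$(\bar t,\bar x)$. If $w=u$ there, then $\psi$ touches $u$ and we are done.
Otherwise let $\bar s$ be a maximizer, and set $g(t,x,s)=\zeta(t,x-se/2,s)$.
Then
\[
\varphi(t,x,s)=\psi(t,x-se)+Ps-\lambda mg
\]
touches $u$ from above at $(\bar t,\bar x+\bar se,\bar s)$. By
\eqref{eq:product} and \eqref{eq:m}, $\cL_\theta(mg)\ge-24m+4m_s/R\ge0$. In
$\cL_\theta[\psi(t,x-se)]$ the two terms containing derivatives in $s$ cancel.
Hence
$\cL_\theta\varphi\le\psi_t+\frac12\Tr(\sigma_\theta\sigma_\theta^*D^2\psi)$,
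and Lemma~\ref{lem:extra} gives $\psi_t+F(D^2\psi)\ge0$ at $(\bar t,\bar x)$.

Lemma~\ref{lem:comp}, with $\xi=0$, $c=0$ and $\tau\to0$, now yields $w\le u$.
Letting $s\downarrow0$ in the definition of $w$, we see that the upper right
Dini derivative of $u$ along $e$ is at most $P-\lambda m_s(t,0)\zeta(t,x,0)$.
On $Q_{1/5}$ we have $\zeta(t,x,0)\ge7$ and $m_s(t,0)\ge\exp(-\mu^2/50)$, so
this number is at most $P-\kappa$.
\end{proof}

\begin{remark}
If $F$ is uniformly elliptic, Theorem~\ref{th:general} applies in all
directions, and also to $u$ minus a linear function. The oscillation of $Du$ is
then halved on passing to a cylinder smaller by a fixed factor. This recovers
the classical H\"older estimate for the gradient of Lipschitz solutions without
the Harnack inequality.
\end{remark}

\section{Optimality}\label{sec:sharp}

\begin{remark}\label{rem:N}
Consider the equation
$u_t+\sup_\theta\frac12\Tr(\sigma_\theta\sigma_\theta^*D^2u)=0$ with constant
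coefficients, in the compact case. If $e\notin\cN$, there are $\theta_0$ and
$p\perp\Ran\sigma_{\theta_0}$ with $\langle p,e\rangle\ne0$. The function
$u=-|\langle p,x\rangle|$ is a viscosity solution. Indeed, on $p^\perp$ it has
no test functions from below, while those from above have $\varphi_t=0$ and
$D^2\varphi\ge0$ on $p^\perp$. Thus $\cN$ is exactly the set of directions along
which all Lipschitz solutions are everywhere differentiable.
\end{remark}

We turn to the modulus of continuity. Write the points of $\R^6$ as
$(x,y,z,\eps)\in\R\times\R^2\times\R^2\times\R$, and consider
\begin{equation}\label{eq:ex}
u_t+\tfrac12u_{xx}
+\tfrac12\max\big\{\lambda_{\min}(D_y^2u),\lambda_{\min}(D_z^2u)\big\}=0,
\qquad t<1,
\end{equation}
where $\lambda_{\min}$ is the smallest eigenvalue. This is an Isaacs equation in
the compact case: one player chooses one of the two planes, and the other a
unit vector in it. By Theorem~\ref{th:main}, for locally Lipschitz solutions
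$u_x$ exists and has locally the modulus \eqref{eq:modulus}.

\begin{theorem}\label{th:sharp}
Equation \eqref{eq:ex} has a viscosity solution $u$, locally Lipschitz in the
space variables, with the following property. For all small $r>0$, if $|y|=r$
and $\eps=2^{-17}(\log\log1/r)^{-1/2}$, then
\[
u_x(r^2,0,y,0,\eps)-u_x(r^2,0,0,y,\eps)\ge2^{-17}(\log\log1/r)^{-1/2}.
\]
In particular $u_x$ is not H\"older continuous in any neighbourhood of the
origin.
\end{theorem}

\begin{proof}
\emph{Step 1: construction.} Let $W$ be a real Brownian motion and let
$\delta=2^{-n}$. For $t\in\delta\mathbb Z$, $t\le1$, and $a_1,a_2\ge0$ define
\begin{align*}
V(1,x,a_1,a_2)&=\max\{\eps x-\sqrt{a_2},\,-\eps x-\sqrt{a_1}\},\\
V(t,x,a_1,a_2)&=\max\big\{\E V(t+\delta,x+W_\delta,a_1+\delta,a_2),\
\E V(t+\delta,x+W_\delta,a_1,a_2+\delta)\big\}.
\end{align*}
This is the value of the following problem. The first variable is
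$X_s=x+W_s-W_t$. At each step the controller adds $\delta$ to $a_1$ or to
$a_2$. At the end she chooses a sign $\iota$, receives $\iota\eps X_1$, and pays
$\sqrt{a_2}$ if $\iota=1$ and $\sqrt{a_1}$ if $\iota=-1$. The function $V$ is
convex in $(x,a_1,a_2)$, is $|\eps|$-Lipschitz in $x$, and satisfies
$V(t,x,a_1,a_2)=V(t,-x,a_2,a_1)$.

Put $u^\delta(t,x,y,z,\eps)=V(t,x,|y|^2,|z|^2)$. The control representation
shows that $u^\delta$ is $1$-Lipschitz in $y$ and in $z$, Lipschitz in $\eps$
with constant $|x|+\sqrt{1-t}$, and $\frac12$-H\"older in $t$ with constant
$|\eps|+2$. After interpolation in $t$, a subsequence therefore converges
locally uniformly to a function $u$. For every convex $\Phi$ and $y\in\R^2$,
\[
\Phi(|y|^2+\delta)=\min_{|\xi|=1}\ \tfrac12\sum_\pm
\Phi\big(|y\pm\sqrt\delta\,\xi|^2\big),
\]
with equality for $\xi\perp y$. Inserting this in the recursion shows that
$u^\delta$ solves a monotone scheme, which by Taylor's formula is consistent
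with \eqref{eq:ex}. The Gaussian tails are negligible because $u^\delta$ is
Lipschitz in $x$. Hence the locally uniform limit $u$ is a viscosity solution,
by the argument of \cite{BS}.

\emph{Step 2: when the controller does not switch.} Let $c_0=2^{-13}$. Let $r$
be small with $r^2$ dyadic, and let $\eps$ be as in the statement, so that
$\eps\le c_0/4$. Take $\delta\le r^2/5$ such that $r^2$ is a grid point. For
$r^2\le t\le1$ let
\[
\Omega_t=\big\{\eps|W_s-W_t|\le c_0\sqrt s/4\ \text{ for all }s\in[t,1]\big\}.
\]
We split $[t,1]$ dyadically and use
$\mathbb P(\sup_{s\le T}|W_s|>\ell)\le2\exp(-\ell^2/2T)$. For small $r$ this
gives
\[
\mathbb P(\Omega_t^c)\le2\big(1+2\log_2\tfrac1r\big)
\exp\Big(-\frac{c_0^2}{64\eps^2}\Big)
=2\big(1+2\log_2\tfrac1r\big)\big(\log\tfrac1r\big)^{-4}\le\frac14 .
\]
Define $v(t,x,d)=V(t,x,\frac{t+d}2,\frac{t-d}2)$ for $|d|\le t$. The two moves
are now $d\mapsto d\pm\delta$, and $v(t,0,\cdot)$ is even and convex. In Step~3
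we prove that
\begin{equation}\label{eq:ind}
v(t,0,t/4)-v(t,0,0)\ge c_0\sqrt t
\end{equation}
at all grid points $t\in[r^2,1]$. We first record a consequence.

\smallskip
\noindent$(*)$ \emph{Let $t\ge r^2$, and suppose that \eqref{eq:ind} holds at
all grid points after $t$. Consider an optimal trajectory $(X_s,d_s)$ with
$X_t=0$. On $\Omega_t$, once $|d_s|\ge s/2$, all subsequent moves and the final
sign $\iota$ have the sign of $d_s$.}
\smallskip

Indeed, by symmetry suppose that $d_s\ge s/2$. If $s<1$, let
$\Phi(d)=\E v(s+\delta,x+W_\delta,d)$, evaluated at $x=X_s$. Then
\[
\Phi\big((s+\delta)/4\big)-\Phi(0)\ge
c_0\sqrt{s+\delta}-2\eps\big(|X_s|+\sqrt\delta\big)>0 .
\]
Being convex, $\Phi$ is strictly increasing to the right of $(s+\delta)/4$.
Since $d_s-\delta\ge(s+\delta)/4$, the move $+\delta$ is the only optimal one,
and it preserves the inequality $d_s\ge s/2$. At time $1$ we then have
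$\sqrt{a_1}-\sqrt{a_2}\ge(\sqrt3-1)/2>2\eps|X_1|$, so $\iota=1$.

\emph{Step 3: proof of \eqref{eq:ind}.} We use backward induction. Assume
\eqref{eq:ind} at the grid points after $t$, and take an optimal strategy from
$(t,0,0)$. Let $\tau$ be the total amount added to the coordinate $a_i$ which
is paid for at the end. We claim that
\begin{equation}\label{eq:tau}
\mathbb P(\tau\le3t)\ge1/2 .
\end{equation}
This is trivial if $4t>1$. Otherwise we compare with the strategy which moves
up until time $4t$. By Jensen's inequality,
\[
v(4t,0,3t)\le v(t,0,0)=\E v(4t,X_{4t},d_{4t})
\le\E v(4t,0,d_{4t})+2\eps\sqrt t .
\]
We have $|d_{4t}|\le3t$. Convexity and \eqref{eq:ind} at time $4t$ give
$v(4t,0,3t)-v(4t,0,2t)\ge2c_0\sqrt t$. Hence
$\mathbb P(|d_{4t}|<2t)\le\eps/c_0\le1/4$. On
$\Omega_t\cap\{|d_{4t}|\ge2t\}$, by $(*)$, nothing is added to the paid
coordinate after time $4t$. This proves \eqref{eq:tau}.

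Now start from $d=\pm t/4$, and use the same moves and the same sign $\iota$,
as functions of the Brownian path. The paid coordinate starts from
$t/2\pm t/8$ instead of $t/2$. Averaging the two payoffs, we get
\[
v(t,0,t/4)-v(t,0,0)\ge
\E\Big[\sqrt{\tfrac t2+\tau}-\tfrac12\sum_\pm\sqrt{\tfrac t2+\tau\pm\tfrac t8}\Big].
\]
The integrand is nonnegative. On $\{\tau\le3t\}$ it is at least
$\frac12(t/8)^2\cdot\frac14(4t)^{-3/2}=2^{-12}\sqrt t$. Together with
\eqref{eq:tau} this gives \eqref{eq:ind}.

\emph{Step 4: conclusion.} Take an optimal strategy from $t=r^2$, $x=0$,
$d=r^2$. By $(*)$, $\mathbb P(\iota=1)\ge3/4$, so $\E\iota\ge1/2$. Using this
strategy from a point $x>0$ we obtain
\[
V(r^2,x,r^2,0)\ge V(r^2,0,r^2,0)+\eps x/2 .
\]
Let $\delta\to0$ and then $x\to0$. We get $u_x(r^2,0,y,0,\eps)\ge\eps/2$, and by
symmetry $u_x(r^2,0,0,y,\eps)\le-\eps/2$. Since $u_x$ is continuous, the
restriction that $r^2$ be dyadic can be dropped.
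\end{proof}

\begin{remark}
No better uniform estimate holds on the sections $x\mapsto u$ either. Suppose
that $u_x$ had a modulus $\omega$ in $x$, uniformly in the other variables near
the origin. Comparing $u_x$ with difference quotients of step $\sqrt r$ would
give it the modulus $2\omega(\sqrt r)+C\sqrt r$ in all the space variables.
Hence $\omega(r)\ge c(\log\log1/r)^{-1/2}$ for small $r$. The H\"older estimates
of \cite{RS,DFS} thus depend on the special structure assumed there.
\end{remark}

\section{Value functions of problems with unbounded operators}\label{sec:unb}

\subsection{Regularity of the value function}

We now add the term $\langle Ax,Du\rangle$ to \eqref{eq:pde}. Following
\cite{RS}, we consider the value function of the associated stochastic problem.

\begin{assumption}\label{ass:A}
The operator $A$ generates a strongly continuous semigroup of contractions $S$
on $H$. The sets $\cA,\cB$ are compact metric spaces. The functions
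$\sigma,b,f$ are continuous on $\Theta\times[0,T]\times H$, and Lipschitz in
$x$ uniformly in $(\theta,t)$. The function $h\colon H\to\R$ is Lipschitz.
\end{assumption}

Let $W$ be a cylindrical Wiener process in $\Xi$. Controls starting at time $t$
are progressively measurable for the augmented filtration generated by the
increments of $W$ after $t$. Given a control $\theta(\cdot)$, let $X$ be the
mild solution of
\[
dX_s=\big(AX_s+b_{\theta_s}(s,X_s)\big)ds+\sigma_{\theta_s}(s,X_s)\,dW_s,
\qquad X_t=x,
\]
and put
$J^{\theta(\cdot)}_{t,s}g(x)=\E\big[\int_t^sf_{\theta_r}(r,X_r)dr+g(X_s)\big]$.
For a nonempty closed set $\Theta_0\subset\Theta$, consider the supremum, or the
infimum, of $J^{\theta(\cdot)}_{t,s}g$ over $\Theta_0$-valued controls. The
dynamic programming principle \cite[Section~2.3]{FGS} says that, on Lipschitz
functions, the resulting operator for $[t,s']$ is the composition of those for
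$[t,s]$ and $[s,s']$.

We define the value of the game by the min-max construction of
\cite{Nisio,FS}. Let
\[
\cT_{t,s}g=\inf_{\alpha\in\cA}\sup_{\beta(\cdot)}J_{t,s}^{\alpha,\beta(\cdot)}g,
\qquad u_n(t,\cdot)=\cT_{t,t_1}\cT_{t_1,t_2}\cdots\cT_{t_{j-1},t_j}h,
\]
where $t_1<\dots<t_j=T$ are the points of $2^{-n}T\mathbb Z$ in $(t,T]$. By
dynamic programming, $\cT_{t,s}\cT_{s,s'}\le\cT_{t,s'}$. So $u_n$ decreases to a
function $u$, which is the value. If $\cA$ is a singleton, $u$ is the value
function of an optimal control problem. If $\Theta$ is a singleton and $f=0$,
then $u(t,x)=\E h(X_T)$, as in \cite{RS}.

\begin{theorem}\label{th:unb}
Under Assumption~\ref{ass:A}, the value $u$ is continuous and Lipschitz in $x$.
Conclusions (ii) and (iii) of Theorem~\ref{th:main} hold for $u$ on
$(0,T)\times H$, with $\cN$ given by \eqref{eq:N}.
\end{theorem}

\begin{proof}
We remove $A$ by the moving frame method of \cite{FTT}. By the dilation theorem
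\cite[Ch.~I]{SF}, there are a separable Hilbert space $\widetilde H\supset H$
and a strongly continuous unitary group $U$ on it such that $S_t=\pi U_t|_H$ for
$t\ge0$. Here $\pi$ is the orthogonal projection onto $H$. Define
\begin{gather*}
\tilde\sigma_\theta(t,y)=U_{-t}\sigma_\theta(t,\pi U_ty),\qquad
\tilde b_\theta(t,y)=U_{-t}b_\theta(t,\pi U_ty),\\
\tilde f_\theta(t,y)=f_\theta(t,\pi U_ty),\qquad\tilde h(y)=h(\pi U_Ty).
\end{gather*}
These data satisfy Assumption~\ref{ass:A} in $\widetilde H$ with $A=0$. Let
$Y,\widetilde J,\widetilde\cT,\tilde u_n,\tilde u,\widetilde F$ be the
corresponding objects.

The closed subspaces
$\widetilde H_t=\{y:\pi U_sy=S_{s-t}\pi U_ty\text{ for all }s\ge t\}$ increase
with $t$, and $U_{-t}H\subset\widetilde H_t$. If $Y_t=y\in\widetilde H_t$, then
$Y_s\in\widetilde H_s$, and $\pi U_sY_s$ is the mild solution starting from
$\pi U_ty$. Backward induction gives $\tilde u_n(t,y)=u_n(t,\pi U_ty)$ for
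$y\in\widetilde H_t$. Hence
\begin{equation}\label{eq:frame}
u(t,x)=\tilde u(t,U_{-t}x).
\end{equation}

We show that $\tilde u$ is a viscosity solution. By standard estimates,
$\widetilde\cT_{t,s}$ raises a Lipschitz constant $L$ to at most
$(L+C(s-t))\exp(C(s-t))$. So the $\tilde u_n$ are Lipschitz in $y$, uniformly in
$t$ and $n$. Let $\alpha\in\cA$, and let $\Theta_0$ be a closed set whose
projection on $\cA$ is onto. Let $s>t$ be a dyadic point of $[0,T]$. For large
$n$, dynamic programming gives
\begin{equation}\label{eq:dpp}
\inf_{\theta(\cdot)\in\Theta_0}\widetilde J_{t,s}^{\theta(\cdot)}\tilde u_n(s,\cdot)
\le\tilde u_n(t,\cdot)\le
\sup_{\beta(\cdot)}\widetilde J_{t,s}^{\alpha,\beta(\cdot)}\tilde u_n(s,\cdot).
\end{equation}
Taking $s=T$ shows that the $\tilde u_n$ have uniformly linear growth.

For a fixed starting point, the laws of $Y_s$ are tight as the control varies.
Indeed, the Euler approximations, in which the state is frozen at grid times,
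converge in $L^2$ uniformly in the control. Each of them is tight by induction
on the steps, because the coefficients map compact sets of states into compact
subsets of $\widetilde H$ and $L_2(\Xi,\widetilde H)$, uniformly in
$(\theta,t)$. Since $\tilde u_n(s,\cdot)\to\tilde u(s,\cdot)$ uniformly on
compact sets and $Y_s$ is bounded in $L^2$, \eqref{eq:dpp} holds also for
$\tilde u$. In particular $\tilde u$ is continuous in $t$.

Let $\varphi$ be a test function at $(t,y)$. We may take it to be a polynomial
which touches $\tilde u$ globally in space, for times near $t$. If $\varphi$
touches from above, we apply It\^o's formula in the right inequality of
\eqref{eq:dpp} and let $s\downarrow t$. As $\alpha$ is arbitrary, this gives
$\varphi_t+\widetilde F\ge0$. Suppose that $\varphi$ touches from below and that
$\varphi_t+\widetilde F>c>0$ at $(t,y)$. Then the closed set
\[
\Theta_0=\big\{\theta:\ \varphi_t
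+\tfrac12\Tr(\tilde\sigma_\theta\tilde\sigma_\theta^*D^2\varphi)
+\langle\tilde b_\theta,D\varphi\rangle+\tilde f_\theta\ge c
\ \text{ at }(t,y)\big\}
\]
projects onto $\cA$. The left inequality of \eqref{eq:dpp} gives
$0\ge c(s-t)+o(s-t)$, which is impossible.

Thus Theorem~\ref{th:main} applies to $\tilde u$. Its space of noise directions
at $(t,U_{-t}x)$ is $U_{-t}\cN(t,x)$. The maps $(t,x)\mapsto U_{-t}x$ and
$t\mapsto U_{-t}e$ are continuous, and $\tilde u$ is Lipschitz in $y$. So strict
differentiability and continuity of the derivative pass to $u$ through
\eqref{eq:frame}.
\end{proof}

\subsection{The hedging formula}

\begin{corollary}
Let Assumption~\ref{ass:A} hold, with $\cA$ a singleton and $f=0$. Suppose that
$\overline{\Ran\sigma_\theta(t,x)}$ does not depend on $\theta$. Then, for every
control and the corresponding state process with $X_0=x$,
\[
h(X_T)\le u(0,x)+\int_0^T\big\langle D_\cN u(t,X_t),
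\sigma_{\theta_t}(t,X_t)\,dW_t\big\rangle\qquad\mathbb P\text{-a.s.}
\]
Equality holds if $\Theta$ is a singleton.
\end{corollary}

\begin{proof}
By dynamic programming, $u(t,X_t)$ is a continuous supermartingale, and its
supremum is square integrable. Hence
\[
u(t,X_t)=u(0,x)+\int_0^t\langle Z_s,dW_s\rangle-C_t,
\]
where $Z$ and $C_T$ are square integrable, $C$ is nondecreasing and $C_0=0$. If
$\Theta$ is a singleton, then $C=0$. It remains to identify $Z$. Fix $k\in\Xi$,
write $\Delta W=W_{t+\delta}-W_t$ and $\sigma_t=\sigma_{\theta_t}(t,X_t)$, and
put
\[
I_\delta(t)=\delta^{-1}\,\E\big[u(t+\delta,X_{t+\delta})
\langle k,\Delta W\rangle\,\big|\,\mathcal F_t\big].
\]
The contribution of $C$ to $I_\delta$ has norm in $L^1(dt\otimes\mathbb P)$ at
most $\E[C_T\sup_t|\langle k,\Delta W\rangle|]$, which tends to $0$. Therefore
$I_\delta\to\langle Z,k\rangle$ in $L^1$.

On the other hand,
$X_{t+\delta}=S_\delta X_t+\sigma_t\Delta W+o(\sqrt\delta)$ in
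$L^2(dt\otimes\mathbb P)$, and $u$ is Lipschitz in $x$. Up to an error vanishing
in $L^1$, $I_\delta(t)$ therefore equals
\[
\E'\Big[\frac{u(t+\delta,S_\delta X_t+\sqrt\delta\,\sigma_t\gamma)
-u(t+\delta,S_\delta X_t)}{\sqrt\delta}\,\langle k,\gamma\rangle\Big],
\]
where $\E'$ integrates an independent standard cylindrical Gaussian vector
$\gamma$ in $\Xi$. Almost surely $\sigma_t\gamma\in\cN(t,X_t)$. By strict
differentiability and dominated convergence, the last expression converges to
$\langle D_\cN u(t,X_t),\sigma_tk\rangle$. Hence $Z_t=\sigma_t^*D_\cN u(t,X_t)$.
\end{proof}

In the model of Section~\ref{sec:finance} we have
$\sigma_\theta=(\nu_\theta,0)$ and $\cN=\R\times\{0\}$. The stochastic integral
is then $\int_0^TD_{x_0}u(t,X_t)\,dR_t$, which gives the formula stated there.

\end{document}
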